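\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\co}{\colon\thinspace}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\gG}{\mathcal{G}}
\newcommand{\lL}{\mathcal{L}}
\newcommand{\aA}{\mathcal{A}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MUP}{\mathrm{MUP}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\Tel}{\mathrm{Tel}}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
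\DeclareMathOperator*{\colim}{colim}

\title{Skeleta and telescopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a compact associative ring spectrum acts on the telescope of a finite complex of type $h$ if and only if it has a nonzero finite-dimensional representation over the Morava $K$-theory $K(h)$. In particular, a map of finite spectra is zero in $K(h)$-homology if and only if it becomes null after smashing with some telescope.

We apply this to the standard finite approximations to $\MU$, $\BP$ and $H\mb F_p$. Ravenel's spectra $X(m)$ and $T(m)$ are telescopically faithful at every height. The spectrum $Y(n)=v_n^{-1}y(n)$ has the Bousfield class of a type $n$ telescope, and it is an infinite wedge of such telescopes, as conjectured by Mahowald, Ravenel and Shick. It follows that the telescope conjecture fails for $y(n)$ when $n\geq 2$, and for every $X(m)$ and $T(m)$.
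\end{abstract}

\tableofcontents

\section{Introduction}

Chromatic homotopy theory studies a spectrum by smashing it with $\MU$, where it becomes accessible to algebra, and then descending to the sphere. For $v_h$-periodic homotopy this method has a defect. If $\Tel(h)$ is the telescope of a $v_h$-self map on a finite complex of type $h$, then $\MU\otimes\Tel(h)$ has the Bousfield class of $K(h)$. Burklund--Hahn--Levy--Schlank proved that $\Tel(h)$ itself does not when $h\geq 2$ \cite{BHLS}. Some periodic information is therefore lost on the way from the sphere to $\MU$.

That passage can be made in stages. Ravenel's spectra $X(m)$ and $T(m)$ approximate $\MU$ and $\BP$ \cite{Rav86}, and the spectra $y(n)$ approximate $H\mb F_p$ \cite{Mah,MRS}. Beardsley and Lawson explained in what sense such approximations are finite: $T(m)$ and the $2$-primary $y(n)$ are \emph{skeleta} in the category of associative ring spectra \cite{BL}. As spectra, however, they are infinite complexes, and it is not clear how much periodic information they retain. We will show that they retain all of it, by establishing the following property.

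\begin{defn*}
A ring spectrum $A$ \emph{acts on a telescope of height $h$} if there is a finite spectrum $V$ of type $h$ such that $v_h^{-1}V$ admits the structure of an $A$-module.
\end{defn*}

Such a telescope is a retract of its smash product with $A$, so $A$ cannot annihilate anything that the telescope detects. There is an evident necessary condition for an action to exist, because $A$ must then act on the finite $K(h)$-module $K(h)\otimes V$. Our main result says that for rings with finitely many cells this is the only condition.

\begin{thm*}[Theorem~\ref{thm:compact}]
Let $A$ be a compact object in the $\infty$-category of $p$-local $\mb E_1$-rings, and let $h\geq 1$. Then $A$ acts on a telescope of height $h$ if and only if there is a ring map $A\to \End(W)\otimes K(h)$ for some nonzero finite wedge of spheres $W$.
\end{thm*}

The essential case is $A=X(m)$, and the proof has a geometric outline. The ring $K(h)_*X(m)$ is the coordinate ring of an affine space of dimension $m-1$. This space contains a finite subscheme, consisting of the truncated automorphisms of the Honda formal group law. We compactify the affine space to a projective space, whose homogeneous coordinate ring is realized by a graded $\mb E_2$-ring that is a \emph{finite} spectrum in each weight. Jeff Smith's idempotents then give a perfect graded module supported on the finite subscheme. This support misses the hyperplane at infinity, so the graded pieces of the module eventually have constant $K(h)$-homology. The pieces are finite spectra, and for maps between finite spectra $K(h)$ and $\Tel(h)$ detect the same equivalences.

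\subsection{Main applications}

Mahowald, Ravenel and Shick proposed to disprove the telescope conjecture by computing the homotopy of $Y(n)=v_n^{-1}y(n)$. They conjectured that $Y(n)$ has the Bousfield class of a type $n$ telescope, which is the telescope conjecture with $Y(n)$ in place of $K(n)$. They also made the stronger conjecture that $Y(n)$ is a wedge of telescopes \cite[\S 3]{MRS}. We prove both.

\begin{thm*}[Theorems~\ref{thm:Yclass} and~\ref{thm:Ywedge}]
At every prime and for every $n\geq 1$, the spectrum $Y(n)$ has the same Bousfield class as $\Tel(n)$. It is equivalent to an infinite wedge of telescopes of $v_n$-self maps on finite complexes of type $n$.
\end{thm*}

The counterexamples of \cite{BHLS} come from algebraic $K$-theory. They imply that the telescope conjecture fails for the sphere, but this alone says nothing about an infinite complex, which might annihilate the difference as $\MU$ does. Combining \cite{BHLS} with the results here shows that $y(n)$ is a counterexample at height $n$ for every $n\geq 2$, as Mahowald, Ravenel and Shick expected. We do not address their conjectural computation of $\pi_*Y(n)$.

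Similarly, $X(m)\otimes\Tel(h)$ and $T(m)\otimes\Tel(h)$ have the Bousfield class of $\Tel(h)$ for all $m$ and $h$ (Theorem~\ref{thm:XT}). This contrasts with Ravenel's theorem that the Bousfield classes of the $T(m)$ themselves strictly decrease \cite[\S 3]{Rav84}. In particular, the telescope conjecture holds for a spectrum $Z$ if and only if it holds for $X(m)\otimes Z$. It therefore holds for every spectrum of finite chromatic defect, extending an observation of Carrick about Wood-type spectra \cite{Car}.

Finally, we obtain a description of the maps detected by Morava $K$-theory purely in terms of telescopes. The nilpotence theorem \cite{DHS,HS} implies that a $K(h)$-null map $f$ of finite spectra has a smash power that vanishes on a given telescope. We show that for a suitable telescope no power is needed.

\begin{thm*}[Theorem~\ref{thm:maps}]
A map $f$ of finite spectra has $K(h)_*f=0$ if and only if $f\otimes v_h^{-1}V$ is null for some finite spectrum $V$ of type $h$.
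\end{thm*}

\subsection{Outline}

Section~\ref{sec:telescopes} recalls the category of telescopes and the consequences of acting on one.

Section~\ref{sec:graded} describes the graded model for $X(m)$, which comes from work of Mitchell and Hahn--Yuan, and writes down equations for the finite subscheme.

Section~\ref{sec:modules} constructs the required $X(m)$-module and proves the theorem on compact rings. Smith's construction normally takes place in a symmetric monoidal category. We show that it can be carried out with only an $\mb E_2$-ring.

Section~\ref{sec:finiteness} concerns the difference between a telescope and a retract of one. It adapts the self-map arguments of Hopkins--Smith, and is used only in the proof of Theorem~\ref{thm:Ywedge}.

Section~\ref{sec:applications} contains the applications. The splitting of $Y(n)$ uses the triple loop space construction of \cite{MRS}.

\subsection{Notation and conventions}

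We fix a prime $p$ and a height $h\geq 1$, and put $q=p^h$. All spectra are $p$-local. A ring is an $\mb E_1$-ring spectrum, and modules are left modules unless we say otherwise. We follow \cite{MRS} in writing $y(n)$ for the connective spectrum that is called $Y(n)$ in \cite{BL}.

Let $v_i\in\MU_*$ be the coefficient of $x^{p^i}$ in the universal $p$-series, and let $v=v_h$. The Honda formal group law over $\mb F_p[v]$ has $p$-series $vt^q$. Put $x_0=p$, and choose polynomial generators $x_j\in\MU_{2j}$ so that $x_{q-1}=v$ and the others vanish on the Honda law. Each $\MU/x_j$ admits an $\mb E_1$ $\MU$-algebra structure \cite{Ang}, and we fix one. With tensor products taken over $\MU$, we set
\[
A_r=\bigotimes_{0\leq j\leq r,\ j\neq q-1}\MU/x_j,\qquad k(h)=\colim_r A_r,\qquad K=K(h)=v^{-1}k(h).
\]

\section{Telescopes}
\label{sec:telescopes}

\subsection{Definitions}

The finite localization $L_h^f$ is smashing. It annihilates the finite spectra of type greater than $h$, and takes a finite spectrum of type $h$ to the telescope of a $v_h$-self map \cite{Mil}.

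\begin{defn}
A \emph{telescope} (of height $h$) is a spectrum equivalent to $L_h^fV$ for a finite spectrum $V$ of type exactly $h$. We write $\Tel(h)$ for any one of these. We write $\cC$ and $\lL$ for the thick and the localizing subcategories of spectra that they generate.
\end{defn}

We use the following standard consequences of the thick subcategory and periodicity theorems \cite{HS}.
\begin{enumerate}
\item The telescopes, together with $0$, form a triangulated subcategory. Every object of $\cC$ is a retract of a telescope, and any one telescope generates $\cC$.
\item The category $\lL$ is closed under smashing with arbitrary spectra, and its compact objects form $\cC$. A $\Tel(h)$-acyclic object of $\lL$ is zero.
\item Every object of $\lL$ is $K(i)$-acyclic for $0\leq i\leq\infty$, $i\neq h$.
\end{enumerate}

We also use the nilpotence theorem in the following form.

\begin{thm}[{\cite[Theorem 3]{HS}}]
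\label{thm:nilpotence}
An element in the homotopy of a ring is nilpotent if its $K(i)$-Hurewicz image is nilpotent for all $0\leq i\leq\infty$.
\end{thm}

\begin{cor}
\label{cor:acyclic}
A $K(h)$-acyclic perfect module over any ring is $\Tel(h)$-acyclic. A $K(h)$-acyclic object of $\cC$ is zero.
\end{cor}

\begin{proof}
If $A$ is a $K(h)$-acyclic ring and $V$ has type $h$, then the ring $A\otimes L_h^f\End(V)$ has no Morava $K$-theory, so it is zero. If $N$ is a $K(h)$-acyclic perfect module, its endomorphism ring lies in the thick subcategory of spectra generated by $N$. This ring is therefore $\Tel(h)$-acyclic, and it acts on $N$. If $Z$ is a $K(h)$-acyclic retract of $L_h^fV$, then $\End(Z)$ is a retract of $DV\otimes Z$, and so is a ring with no Morava $K$-theory.
\end{proof}

\subsection{Faithfulness}

\begin{defn}
A spectrum $Z$ \emph{satisfies the telescope conjecture at height $h$} if $L_{\Tel(h)}Z\to L_{K(h)}Z$ is an equivalence.
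\end{defn}

Let $V$ have type $h$, and let $\Phi\in\lL$ be the fiber of $L_h^fV\to L_hV$. The map in the definition is an equivalence if and only if it is one after smashing with $V$. Both $L_h^f$ and $L_h$ are smashing, so this happens if and only if $\Phi\otimes Z=0$. We have $\MU\otimes\Phi=0$ \cite[\S 7.5]{Rav92}, while $\Phi\neq0$ for $h\geq2$ \cite{BHLS}.

\begin{prop}
\label{prop:faithful}
Suppose that $A$ acts on a telescope of height $h$.
\begin{enumerate}
\item The spectrum $A\otimes\Tel(h)$ has the same Bousfield class as $\Tel(h)$.
\item A spectrum $Z$ satisfies the telescope conjecture at height $h$ if and only if $A\otimes Z$ does.
\item If $h\geq 2$, then $A$ does not satisfy the telescope conjecture at height $h$.
\end{enumerate}
\end{prop}

\begin{proof}
We may take $\Tel(h)$ to be an $A$-module. It is then a retract of $A\otimes\Tel(h)$, which proves (1). It follows that $A$ annihilates no nonzero object of $\lL$. Applying this to $\Phi\otimes Z$ gives (2), and taking $Z=\mb S$ gives (3).
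\end{proof}

\section{A graded model for $X(m)$}
\label{sec:graded}

\subsection{The graded ring}

Fix $m\geq2$, and let $X=X(m)$ be the Thom spectrum of $\Omega SU(m)\to\Omega SU\simeq BU$. This is an $\mb E_2$-ring, and the $\mb E_2$-map $X\to\MU$ is $(2m-1)$-connected. Our geometric input is the following. The homology calculation is due to Mitchell, and the $\mb E_2$-structure to Hahn--Yuan.

\begin{thm}[{\cite{Mit}, \cite[\S 4]{HY}}]
For $w\geq0$, the degree $w$ component of $\Omega U(m)$ contains a finite complex $F_w$ with only even cells, where $F_0$ is a point and $F_1$ is the standard copy of $\CP^{m-1}$. The inclusion $\coprod_wF_w\to\Omega U(m)$ can be made a map of $\mb E_2$-spaces. The ring $H_*(\coprod_w F_w)$ is the symmetric algebra on $H_*(F_1)$, and $H_*\Omega U(m)$ is obtained from it by inverting the class of a point of $F_1$.
\end{thm}

Take Thom spectra along $\Omega U(m)\to\Omega U\simeq\mb Z\times BU$, and grade them by the component, which we call the \emph{weight}. We obtain maps of graded $\mb E_2$-rings
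\[
R\to R[b_0^{-1}]\to\MUP
\]
whose weight zero parts are $\mb S\to X\to\MU$. We have $R_1\simeq\Sigma^\infty\CP^m$, and the map $R_1\to\MUP_1\simeq\Sigma^2\MU$ is the complex orientation $x$. The class $b_0\in\pi_2R_1$ is the bottom cell. The Thom isomorphism shows that the middle ring is the mapping telescope of $b_0$ on $R$, as a left or as a right module. It also shows that $R_w$ is finite, with $\binom{w+m-1}{m-1}$ cells, all even. We have
\[
\MU_*R=\MU_*[b_0,\dots,b_{m-1}],
\]
where $b_j\in\MU_{2j+2}(R_1)$ is dual to $x^{j+1}$. We write $\beta_j$ for the image of $b_j$ in
\[
P=K_*R=K_*[\beta_0,\dots,\beta_{m-1}].
\]

All $R$-modules will be graded, and $N(k)$ denotes the shift with $N(k)_w=N_{w-k}$. Because $R$ is $\mb E_2$, its modules form a monoidal category under $\otimes_R$, linear over graded spectra. For an $R$-module $N$, the sum $K_*N=\bigoplus_wK_*N_w$ is a $P$-module. If $N$ is perfect, then each $N_w$ is a finite spectrum and $K_*N$ is finitely generated, because $P$ is Noetherian.

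Since $R[b_0^{-1}]$ has a unit of weight one, its graded modules are equivalent to $X$-modules. Base change therefore gives a monoidal functor from $R$-modules to $X$-modules,
\[
N\mapsto N_\infty\simeq\colim_w\Sigma^{-2w}N_w,
\]
where the colimit is taken along $b_0$. Finally, the map $P\to\pi_*(K\otimes_{\MU}\MUP)$ sends $\beta_j$ to zero for $j>0$, because it is given in weight one by pairing with $x$.

\subsection{Equations for the Honda law}

For $1\leq j\leq m-1$ define elements of weight $q$ in $P$ by
\[
\alpha_j=v^{j+1}\beta_0^{q-1}\beta_j-v\beta_j^q,
\]
and let $\mf a=(\alpha_1,\dots,\alpha_{m-1})$. When $\beta_0=1$, their vanishing says that the truncated series $\sum\beta_jt^{j+1}$ commutes with $vt^q$. We will use two properties of this ideal:
\begin{equation}
\label{eq:ideal}
\mf a\subset(\beta_1,\dots,\beta_{m-1}),\qquad \mf a+(\beta_0)=(\beta_0,\beta_1^q,\dots,\beta_{m-1}^q).
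\end{equation}

If $E$ is a spectrum with even cells, a class $f\in\pi_*(E\otimes R)$ has a Hurewicz image in $K_*E\otimes_{K_*}P$. We call its components with respect to a homogeneous basis of $K_*E$ the \emph{coordinates} of $f$. The ideal that they generate is independent of the basis.

\begin{prop}
\label{prop:section}
There is a finite wedge $E'$ of even suspensions of $\MU$ and a class $f\in\pi_0(E'\otimes R_q)$ whose coordinates generate $\mf a$.
\end{prop}

\begin{proof}
Let $b(x)=\sum_{j<m}b_jx^{j+1}$, and let $a_j\in\MU_*(R_q)$ be the coefficient of $x^{q(j+1)}$ in
\[
\Psi(x)=b_0^{q-1}\,b([p](x))-v\,b(x)^q.
\]
Let $E'=\bigoplus_{j=1}^{m-1}\Sigma^{-|a_j|}\MU$ and $f=(a_1,\dots,a_{m-1})$.

We compute the Hurewicz image of $a_j$ in the commutative $\mb F_p$-algebra $K_*\MU\otimes_{K_*}P$. Let $t$ be the orientation coming from $K$. Then $x=g(t)$ for a strict isomorphism $g$ with coefficients in $K_*\MU$. Thus $[p](x)=g(vt^q)$, and in particular the Hurewicz image of $v$ is $v$. Put $\beta(t)=\sum_{j<m}\beta_jt^{j+1}$. Both $b(x)$ and $\beta(t)$ represent the cohomology class of $\CP^m$ given by its inclusion into $R$, so
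\[
b(g(t))\equiv\beta(t)\mod t^{m+1}.
\]
We may substitute $vt^q$ for $t$ in this congruence, or raise it to the $q$th power. Doing both gives
\[
\Psi(x)\equiv\beta_0^{q-1}\beta(vt^q)-v\beta(t)^q=\sum_{j=1}^{m-1}\alpha_jt^{q(j+1)}\mod t^{q(m+1)}.
\]
Now $t^q=g^{-1}(x)^q$ is a power series in $x^q$ with leading coefficient $1$. Hence $a_j$ has Hurewicz image $\alpha_j+\sum_{i<j}c_{ji}\alpha_i$ for some $c_{ji}\in K_*\MU$. All coordinates of this element lie in $\mf a$. In a basis of $K_*\MU$ containing $1$, its coordinate at $1$ is congruent to $\alpha_j$ modulo $(\alpha_1,\dots,\alpha_{j-1})$. The coordinates therefore generate $\mf a$.
\end{proof}

The class $f$ lifts to a finite skeleton of $E'$. We fix a lift, and so obtain compatible classes $f\in\pi_0(E\otimes R_q)$ for all sufficiently large skeleta $E$. Their coordinates still generate $\mf a$, because $K_*E\to K_*E'$ is split injective.

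\section{Constructing modules}
\label{sec:modules}

\subsection{Transpositions}

Let $L=R(q)$, and define an $R$-module $C$ by the cofiber sequence
\[
L\xrightarrow{f}E\otimes R\xrightarrow{\iota}C.
\]
The category of $R$-modules has no given braiding, so we have no action of the symmetric group on the tensor powers of $C$. However, we will only need to lift the transpositions, and not the relations between them.

\begin{lem}
\label{lem:swap}
If the skeleton $E$ is large enough, there is an $R$-linear self-map $s$ of $C\otimes_RC$ such that $s\circ(\iota\otimes\iota)\simeq(\iota\otimes\iota)\circ\sigma$. Here $\sigma$ is the self-map of $E\otimes E\otimes R$ that exchanges the copies of $E$.
\end{lem}

\begin{proof}
There are equivalences $(E\otimes R)\otimes_RN\simeq E\otimes N\simeq N\otimes_R(E\otimes R)$, natural in $E$ and $N$. They identify the source $G$ of the pushout-product of $\iota$ with itself as the pushout of
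\[
E\otimes C\xleftarrow{\ 1\otimes\iota\ }E\otimes E\otimes R\xrightarrow{(1\otimes\iota)\sigma}E\otimes C.
\]
This diagram has a symmetry that exchanges its ends and is $\sigma$ in the middle. We get a self-map $\tau$ of $G$ extending $\sigma$, compatible with enlarging $E$.

There are cofiber sequences
\begin{gather*}
\Sigma L\otimes_RL\xrightarrow{\theta}G\to C\otimes_RC,\\
E\otimes E\otimes R\to G\to\Sigma(E\otimes L)\oplus\Sigma(E\otimes L),
\end{gather*}
also compatible with enlarging $E$, and $\tau$ exchanges the two summands in the last term. Since $L\otimes_RL$ is free on a class of weight $2q$, we can regard $\theta$ as an element of $\pi_1G_{2q}$. Its two components in $\pi_0(E\otimes L)_{2q}=\pi_0(E\otimes R_q)$ are, up to sign, the maps $f\otimes_RL$ and $L\otimes_Rf$. They are therefore $\epsilon_1f$ and $\epsilon_2f$ for some signs $\epsilon_i$. Thus $\tau\theta-\epsilon_1\epsilon_2\theta$ comes from $\pi_1(E\otimes E\otimes R_{2q})$.

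The colimit of these groups over all skeleta is $\pi_1(E'\otimes E'\otimes R_{2q})$, which is zero because it is a sum of odd $\MU$-homology groups of spectra with even cells. After enlarging $E$ we therefore have $\tau\theta=\pm\theta$. Then $\tau$ extends over the cofiber of $\theta$.
\end{proof}

From now on we fix such an $E$, and let $d$ be its number of cells.

\subsection{Smith's construction}

\begin{thm}[{Smith; see \cite[Appendix C]{Rav92}}]
\label{thm:smith}
For each $d\geq1$ there are an integer $k\geq 1$ and an idempotent $e\in\mb Z_{(p)}[\Sigma_k]$ with the following property. For an $\mb F_p$-vector space $U$, we have $eU^{\otimes k}\neq0$ if and only if $\dim U\geq d$.
\end{thm}

Let $D=C^{\otimes_Rk}$. Write each permutation occurring in $e$ as a product of adjacent transpositions, and replace each transposition by the corresponding map $1\otimes s\otimes1$. This gives a self-map $\wt e$ of $D$, compatible with $e$ along the map
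\[
\iota^{\otimes k}\co E^{\otimes k}\otimes R\to D.
\]
Since $\MU\otimes E$ is a free $\MU$-module on even generators, $\Sigma_k$ acts on $K_*(E^{\otimes k})=(K_*E)^{\otimes k}$ by ordinary permutations. This is true even when $p=2$.

\begin{lem}
\label{lem:support}
The map $\wt e$ has the following properties.
\begin{enumerate}
\item For each coordinate $f_i$ of $f$, it is zero on $(K_*D)[f_i^{-1}]$.
\item It fixes a nonzero element of $\pi_*(K\otimes_XD_\infty)$.
\end{enumerate}
\end{lem}

\begin{proof}
After base change to $\MU\otimes R$, the module $E\otimes R$ is free and $f$ is a column of elements of $\MU_*R$. It follows that, for any $R$-module $N$, the map $N\otimes_Rf$ is given on $K$-homology by multiplication by the column $(f_1,\dots,f_d)$. This is split injective after inverting $f_i$. Hence
\[
K_*(N\otimes_RC)[f_i^{-1}]\cong K_*N\otimes_PU,
\]
where $U$ is the cokernel of $f\co P[f_i^{-1}]\to K_*E\otimes_{K_*} P[f_i^{-1}]$. By induction, $\iota^{\otimes k}$ identifies $(K_*D)[f_i^{-1}]$ with the quotient $U^{\otimes k}$ of $(K_*E)^{\otimes k}\otimes_{K_*} P[f_i^{-1}]$. The map $\wt e$ must act on this quotient as $e$ does. Since $U$ is free of rank $d-1$ over the $\mb F_p$-algebra $P[f_i^{-1}]$, that action is zero.

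For (2), put $\overline C=\MU\otimes_XC_\infty$, so that $\MU\otimes_XD_\infty$ is the $k$th tensor power of $\overline C$ over $\MU$. The base change of $f$ to $K$ is obtained by setting $\beta_j=0$ for $j>0$. It vanishes by \eqref{eq:ideal}, and so $K_*E\to\pi_*(K\otimes_{\MU}\overline C)$ is injective. By the K\"unneth theorem,
\[
(K_*E)^{\otimes k}\to\pi_*(K\otimes_XD_\infty)
\]
is injective. The idempotent $e$ is nonzero on the source because $K_*E$ has dimension $d$.
\end{proof}

\begin{thm}
\label{thm:Xmodule}
There is an $X(m)$-module $M$ whose underlying spectrum is a telescope of height $h$, and such that $K\otimes_{X(m)}M\neq0$.
\end{thm}

\begin{proof}
Let $V$ be a finite spectrum of type $h$. The spectrum of weight-preserving $R$-linear endomorphisms of $V\otimes D$ is finite and rationally trivial, so its $\pi_0$ is a finite ring. Some positive power of $1\otimes\wt e$ is therefore idempotent. Let $N$ be the corresponding summand of $V\otimes D$. It is a perfect $R$-module, and each $N_w$ is a finite spectrum of type at least $h$.

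By Lemma~\ref{lem:support}(1) and the K\"unneth theorem, $(K_*N)[f_i^{-1}]=0$ for all $i$. Since $K_*N$ is finitely generated, it is annihilated by some power $\mf a^r$. The kernel and cokernel of $\beta_0$ on $K_*N$ are then finitely generated modules over $P/(\mf a^r+(\beta_0))$. By \eqref{eq:ideal}, this ring is concentrated in finitely many weights. Consequently there is a $w_0$ such that
\[
b_0\co\Sigma^2N_w\to N_{w+1}
\]
is a $K(h)$-equivalence for all $w\geq w_0$. Its cofiber is a finite spectrum of type greater than $h$, and so it is an $L_h^f$-equivalence.

Let $M=L_h^f\mb S\otimes N_\infty$. This is an $X$-module, and its underlying spectrum is $L_h^f\Sigma^{-2w_0}N_{w_0}$. Lemma~\ref{lem:support}(2) shows that $K\otimes_XM\simeq K\otimes_XN_\infty$ is nonzero. In particular $M\neq0$, so $N_{w_0}$ has type exactly $h$.
\end{proof}

\subsection{Compact algebras}

A ring is \emph{compact} if ring maps out of it commute with filtered colimits. This holds for any ring obtained from $\mb S$ by attaching finitely many $\mb E_1$-cells.

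\begin{thm}
\label{thm:compact}
For a compact ring $A$, the following are equivalent.
\begin{enumerate}
\item There is a ring map $A\to\End(W)\otimes K(h)$ for some nonzero finite wedge of spheres $W$.
\item The ring $A$ acts on a telescope of height $h$.
\end{enumerate}
In particular, every compact ring with a map to $K(h)$ acts on a telescope of height $h$.
\end{thm}

\begin{proof}
If $A$ acts on a telescope $Z$, then it acts on the right $K$-module $Z\otimes K$. This module has the form $W\otimes K$, so (2) implies (1).

Assume (1). By compactness, the map factors through $\End(W)\otimes v^{-1}A_r$ for some $r$. Thus $A$ acts on the $\MU$-module $W\otimes v^{-1}A_r$. Choose $m$ so that $v$ and $x_0,\dots,x_r$ lift to the homotopy of $X=X(m)$. Let $F$ be the tensor product over $X$ of $W\otimes X$ and the modules $X/x_j$, for $j\leq r$ and $j\neq q-1$. Then $F$ is perfect and $\MU\otimes_XF\simeq W\otimes A_r$.

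For $m\leq m'\leq\infty$, with $X(\infty)=\MU$, consider the rings
\[
\End_{X(m')}\big(X(m')\otimes_Xv^{-1}F\big)\simeq\Hom_X\big(F,X(m')\otimes_Xv^{-1}F\big).
\]
The equivalence holds because $v$ acts invertibly on the target. Since $F$ is perfect, the ring for $m'=\infty$ is the colimit of the others. We use compactness again: after increasing $m$, the ring $A$ acts on the $X$-module $v^{-1}F$.

Let $M$ be as in Theorem~\ref{thm:Xmodule} for this $m$. Then $A$ acts on $M\otimes_Xv^{-1}F$, and we claim that this is a telescope. The spectrum $M\otimes_XF$ is obtained from $M\otimes W$ by taking finitely many successive cofibers of self-maps, so it is a telescope or zero. The Hurewicz image of $v$ in $K_*X\subset K_*\MU$ is a unit. By Corollary~\ref{cor:acyclic}, $v$ acts invertibly on $M\otimes_XF$, and so $M\otimes_Xv^{-1}F\simeq M\otimes_XF$. Finally,
\[
K\otimes_X(M\otimes_XF)\simeq(K\otimes_XM)\otimes_{\MU}(W\otimes A_r).
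\]
This is nonzero, because $K\otimes_XM\neq0$ and each $x_j$ with $j\neq q-1$ acts as zero on the homotopy of any $K$-module.
\end{proof}

\section{Finiteness obstructions}
\label{sec:finiteness}

By a theorem of Thomason \cite{Tho}, an object of $\cC$ is a telescope or zero if and only if its class in $K_0(\cC)$ lies in the subgroup generated by telescopes. In this section we show that, up to torsion, this condition can be checked over $\MU$.

For a ring $S$, possibly graded, let $\cC(S)$ be the thick subcategory of $S$-modules generated by the $S\otimes Z$ for $Z\in\cC$ and their weight shifts. These are the compact objects among the $S$-modules whose underlying spectra lie in $\lL$.

\subsection{Self-maps}

Let $R$ be the graded ring of Section~\ref{sec:graded}. We follow the arguments of \cite[\S 3]{HS}.

\begin{defn}
A \emph{$\beta_j$-self map} of $N\in\cC(R)$ is an $R$-linear map $\Sigma^{k(2j+2)}N(k)\to N$, where $k$ is a power of $p$, that induces multiplication by $\beta_j^k$ on $K_*N$.
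\end{defn}

\begin{lem}
\label{lem:central}
Let $g$ and $g'$ be $\beta_j$-self maps of $N$ and $N'$ with the same $k$. For all sufficiently large powers $r$ of $p$, every map $\varphi\co N\to N'$ satisfies $\varphi g^r=(g')^r\varphi$.
\end{lem}

\begin{proof}
We use the following elementary fact twice. If $a$ and $b$ are commuting elements of a ring in which $p$ and $a-b$ are nilpotent, then $a^r=b^r$ for all large powers $r$ of $p$.

The internal mapping object $\Hom_R(N,N')$ lies in $\cC(R)$, and
\[
K\otimes\Hom_R(N,N')\simeq\Hom_{K\otimes R}(K\otimes N,K\otimes N').
\]
Both assertions are clear for $N=R(w)\otimes L_h^fV$, and both are thick conditions on $N$. Moreover, $K\otimes N$ is a perfect $K\otimes R$-module, so any of its self-maps that vanishes on homotopy is nilpotent. Applying Theorem~\ref{thm:nilpotence} to endomorphism rings, we find that a homogeneous self-map of an object of $\cC(R)$ is nilpotent if it is zero on $K$-homology.

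The ring $K\otimes R$ is an algebra over the $\mb E_2$-ring $\MU\otimes R$. Multiplication by $b_j\in\MU_*R$ is therefore a natural transformation on $K\otimes R$-modules. The difference $K\otimes g-b_j^k$ is zero on homotopy, hence nilpotent. After replacing $g$ and $g'$ by powers, we may thus assume that $K\otimes g=b_j^k$ and $K\otimes g'=b_j^k$.

Precomposition with $g$ and postcomposition with $g'$ are now commuting self-maps of $\Hom_R(N,N')$ that agree on $K$-homology. Their difference is nilpotent, and so their $r$th powers agree for large $r$.
\end{proof}

In particular, any two $\beta_j$-self maps of one object have a common power.

\begin{lem}
\label{lem:flag}
There are thick subcategories $\cC(R)=\gG_0\supset\gG_1\supset\dots\supset\gG_m$, closed under weight shifts, with the following properties.
\begin{enumerate}
\item The category $\gG_1$ is generated by the weight shifts of $Z\otimes R/b_0$ for $Z\in\cC$.
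\item Each object of $\gG_m$ is concentrated in finitely many weights.
\item For $j<m$, each object of $\gG_j$ has a $\beta_j$-self map with cofiber in $\gG_{j+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
By the connectivity of $X\to\MU$, the class $b_j$ lifts to $b_j'\in\pi_*(X\otimes\CP^{j+1})$, with $b_0'=b_0$. We regard these as classes in the $\mb E_2$-ring $X\otimes R$. The Hurewicz image of $b'_j$ in $K_*X\otimes_{K_*}P$ is congruent to $\beta_j$ modulo $(\beta_0,\dots,\beta_{j-1})$.

Let $M$ be as in Theorem~\ref{thm:Xmodule}. Define $X\otimes R$-modules by $N^0=M\otimes R$ and $N^{j+1}=N^j/b_j'$. By induction,
\[
K_*N^j=K_*M\otimes_{K_*}P/(\beta_0,\dots,\beta_{j-1}),
\]
and $b_j'$ acts on it as $\beta_j$. Let $\gG_j$ be the thick subcategory of $\cC(R)$ generated by the weight shifts of $N^j$. Property (1) holds because $M$ generates $\cC$, and (2) follows from Corollary~\ref{cor:acyclic}.

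Property (3) holds for $N^j$, so it suffices to show that it is a thick condition. If it holds for $N$, then all sufficiently high $p$-power iterates of any $\beta_j$-self map of $N$ have cofiber in $\gG_{j+1}$.

Suppose that it holds for $N\oplus N'$. The diagonal entries of a $\beta_j$-self map are $\beta_j$-self maps of $N$ and $N'$, and a high iterate of their sum has cofiber in $\gG_{j+1}$. So it holds for $N$.

Suppose that it holds for $N$ and $N'$, and let $N''$ be the cofiber of a map $N\to N'$. By Lemma~\ref{lem:central} we can choose compatible self-maps of $N$ and $N'$. These induce a self-map $g''$ of $N''$ with cofiber in $\gG_{j+1}$. The long exact sequence shows that $(g''_*-\beta_j^k)^2=0$ on $K_*N''$. Hence $(g'')^p$ is a $\beta_j$-self map, and its cofiber is also in $\gG_{j+1}$.
\end{proof}

\subsection{Grothendieck groups}

\begin{prop}
\label{prop:K0}
The kernel of $K_0(\cC)\to K_0(\cC(\MU))$ is torsion.
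\end{prop}

\begin{proof}
The category $\cC(\MU)$ is the filtered colimit of the categories $\cC(X(m))$. An element $z$ of the kernel therefore vanishes in $K_0(\cC(X(m)))=K_0(\cC(R[b_0^{-1}]))$ for some $m\geq 2$.

On $R$-modules with underlying spectra in $\lL$, inverting $b_0$ is the localization away from $\gG_1$. By the Neeman--Thomason theorem \cite{Nee}, the quotient $\cC(R)/\gG_1$ is dense in $\cC(R[b_0^{-1}])$. Dense inclusions are injective on $K_0$ \cite{Tho}, and so
\[
K_0(\gG_1)\to K_0(\cC(R))\to K_0(\cC(R[b_0^{-1}]))
\]
is exact. Thus $R\otimes z=[N]$ for an object $N\in\gG_1$. Evaluating in weight $w\geq0$ and counting the cells of $R_w$, we get
\[
[N_w]=\binom{w+m-1}{m-1}z\quad\text{in }K_0(\cC).
\]

Passing to the cofiber of a $\beta_j$-self map of weight $k_j$ replaces the function $w\mapsto[N_w]$ by $w\mapsto[N_w]-[N_{w-k_j}]$. By Lemma~\ref{lem:flag}, we can do this for $j=1,\dots,m-1$ and arrive at a function that vanishes for large $w$. On the other hand, these $m-1$ differences take the polynomial $\binom{w+m-1}{m-1}$ to the constant $k_1\cdots k_{m-1}$. Hence $k_1\cdots k_{m-1}z=0$.
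\end{proof}

\section{Applications}
\label{sec:applications}

\subsection{Maps of finite spectra}

\begin{thm}
\label{thm:maps}
Let $f\co F\to G$ be a map of finite spectra. Then $K(h)_*f=0$ if and only if $f\otimes Z$ is null for some telescope $Z$ of height $h$.
\end{thm}

\begin{proof}
If $f\otimes Z$ is null, then $K_*f=0$ by the K\"unneth theorem. Conversely, suppose $K_*f=0$. Then $f\otimes K$ is null, so the adjoint $f'\co F\otimes DG\to\mb S$ becomes null after composing with the unit of $K$.

The free ring on $F\otimes DG$ has two augmentations, given by $f'$ and by $0$. Let $A$ be their pushout. This ring is compact, and a ring map $A\to A'$ is a nullhomotopy of $F\otimes DG\to\mb S\to A'$. So $A$ maps to $K$, and by Theorem~\ref{thm:compact} it maps to $\End(Z)$ for some telescope $Z$. This says that $f'\otimes Z$ is null, and hence that $f\otimes Z$ is null.
\end{proof}

\begin{exam}
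Given finitely many elements of positive degree in $\pi_*\mb S$, there is a telescope of each height on which these elements and $p$ all act as zero. At the prime $2$, for instance, there is one annihilated by $2$, $\eta$, $\nu$ and $\sigma$.
\end{exam}

\subsection{$X(m)$ and $T(m)$}

We give $T(m)$ the ring structure of \cite[\S 7.5]{BL}, for which it is a skeleton of $\BP$.

\begin{thm}
\label{thm:XT}
For every $m$ and every $h\geq1$, the rings $X(m)$ and $T(m)$ act on telescopes of height $h$. Hence $X(m)\otimes\Tel(h)$ and $T(m)\otimes\Tel(h)$ have the Bousfield class of $\Tel(h)$. For $h\geq2$, neither $X(m)$ nor $T(m)$ satisfies the telescope conjecture at height $h$.
\end{thm}

\begin{proof}
The action of $X(m)$ is given by Theorem~\ref{thm:Xmodule}, the case $X(1)=\mb S$ being trivial. There is a ring map $\BP\to\MU$ \cite{BM}. Since $T(m)$ is skeletal, the composite $T(m)\to\MU$ lifts along any sufficiently connected map of connective rings, and so it lifts to $X(m')$ for large $m'$. Thus $T(m)$ also acts on a telescope. Now apply Proposition~\ref{prop:faithful}.
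\end{proof}

A spectrum $Z$ has \emph{finite chromatic defect} if, for some $m$, the unit map $X(m)\otimes Z\to\MU\otimes X(m)\otimes Z$ has a retraction \cite[\S 2]{Car}.

\begin{cor}
A spectrum of finite chromatic defect satisfies the telescope conjecture at every height.
\end{cor}

\begin{proof}
Since $\MU\otimes\Phi=0$, the conjecture holds for $X(m)\otimes Z$. Apply Proposition~\ref{prop:faithful}(2).
\end{proof}

\subsection{The Bousfield class of $Y(n)$}

Fix $n\geq1$ and put $\delta=2p^n-2$. Let $J\subset\Omega S^3$ be the $\delta$-skeleton in the James construction. The ring $y=y(n)$ is the Thom spectrum of the loop map
\[
\Omega J\to\Omega^2S^3\to BGL_1(\mb S),
\]
where the second map has Thom spectrum $H\mb F_p$. We recall two calculations from \cite[\S 3]{MRS}.
\begin{enumerate}
\item The map $y\to H\mb F_p$ identifies $H_*(y;\mb F_p)$ with the sub-Hopf algebra $H$ of the dual Steenrod algebra $\aA_*$ generated by $\xi_1,\dots,\xi_n$ and $\tau_0,\dots,\tau_{n-1}$. In particular, this map is $\delta$-connected.
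\item We have $\BP_*y\cong\BP_*/I_n[t_1,\dots,t_n]$, where $I_n=(p,v_1,\dots,v_{n-1})$. In particular, $\MU_*y$ is a free module over $\MU_*/I_n$.
\end{enumerate}
When $p=2$ we use $\tau_i$ to denote Milnor's $\xi_{i+1}$, and $\xi_i$ to denote the square of Milnor's $\xi_i$. With this convention the coproduct is given at all primes by
\[
\psi(\xi_k)=\sum_j\xi_{k-j}^{p^j}\otimes\xi_j,\qquad\psi(\tau_k)=\tau_k\otimes1+\sum_j\xi_{k-j}^{p^j}\otimes\tau_j.
\]
We write $\chi$ for the antipode, $\varepsilon$ for the counit, and $\zeta_k=\chi(\xi_k)$.

\begin{prop}
\label{prop:yacts}
For every $h\geq n$, the ring $y(n)$ maps to $k(h)$ and acts on a telescope of height $h$.
\end{prop}

\begin{proof}
The complex $J$ has one cell in each dimension $0,2,\dots,\delta$. Taking loops and then Thom spectra preserves pushouts, and the Thom spectrum on $\Omega S^2$ is obtained from $\mb S$ by attaching an $\mb E_1$-cell to kill $p$ \cite{AB}. So $y$ is built from $\mb S$ with one $\mb E_1$-cell in each dimension $1,3,\dots,\delta-1$; compare \cite[\S\S 7.4, 7.6]{BL}. In particular it is compact. There is no obstruction to mapping these cells to $k(h)$, because $p=0$ in $\pi_0k(h)$ and $\pi_ik(h)=0$ for $0<i<\delta$. Now apply Theorem~\ref{thm:compact}.
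\end{proof}

For the rest of the paper we take $h=n$. The map $y\to k(n)$ is a homology isomorphism in degrees below $2p^{n+1}-2$. Hence $\tau_{\leq\delta}y\simeq\tau_{\leq\delta}k(n)$, and $v$ lifts uniquely to a class $v_n\in\pi_\delta y$. Let $Y=Y(n)$ be the mapping telescope of right multiplication by $v_n$.

\begin{lem}
\label{lem:Ylocal}
The spectrum $y$ is a filtered colimit of finite spectra of type at least $n$, and $Y\simeq L_n^fy$. In particular, $Y$ is a ring and lies in $\lL$.
\end{lem}

\begin{proof}
For $i<n$, the element $v_i$ vanishes in $\MU_*y$, so $K(i)_*y=0$. Corollary~\ref{cor:acyclic} gives $L_{n-1}^fy=0$, which is the first assertion.

The mod $p$ Hurewicz image of $v_n$ is zero. For degree reasons its image in $k(i)_*y$ is then zero for $i>n$, and is a scalar multiple of $v$ for $i=n$. The action map $k(n)\otimes y\to k(n)$ shows that this scalar is $1$. Thus the perfect $y$-module $y/v_n$ is $K(i)$-acyclic for $i\leq n$, and $y\to Y$ is an $L_n^f$-equivalence by Corollary~\ref{cor:acyclic}. If $F$ is a finite ring of type $n+1$, then $v_n$ is nilpotent in $\pi_*(y\otimes F)$ by Theorem~\ref{thm:nilpotence}. So $Y\otimes F=0$, and $Y$ is $L_n^f$-local.
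\end{proof}

\begin{thm}
\label{thm:Yclass}
The spectrum $Y(n)$ has the same Bousfield class as $\Tel(n)$. For $h\geq\max(n,2)$, the spectrum $y(n)$ does not satisfy the telescope conjecture at height $h$. In particular, for $n\geq2$ the map $Y(n)\to L_ny(n)$ is not an equivalence.
\end{thm}

\begin{proof}
Since $Y\in\lL$, every $\Tel(n)$-acyclic spectrum is $Y$-acyclic. A telescope of height $n$ on which $y$ acts is a module over $L_n^fy=Y$, which gives the converse. The remaining statements follow from Propositions~\ref{prop:yacts} and~\ref{prop:faithful}.
\end{proof}

\subsection{Operations on $Y(n)$}

We need the classes $v_{n+1},\dots,v_{2n}$ in $\pi_*y$. They come from the triple loop space construction of \cite{MRS}. We give the argument because we need to know how they are detected.

\begin{lem}
\label{lem:classes}
For $1\leq i\leq n$ there is a class $v_{n+i}\in\pi_{2p^{n+i}-2}y$ with zero mod $p$ Hurewicz image and the following property. In the homology of the cofiber of $v_{n+i}\co S^{2p^{n+i}-2}\to y$, the Milnor operation $Q_n$ takes the class of the new cell to a nonzero multiple of $\zeta_i^{p^n}$.
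\end{lem}

\begin{proof}
Let $\overline y$ be the cofiber of $y\to H\mb F_p$. It is a $y$-module with homology $\aA_*/H$. We first find a class in $\pi_{2p^{n+i}-1}\overline y$ with nonzero Hurewicz image.

The James--Hopf map gives a $p$-local fiber sequence
\[
F=\Omega^3S^{2p^n+1}\to\Omega J\to\Omega^2S^3\to\Omega^2S^{2p^n+1}.
\]
Under the Thom isomorphism, the last map induces a ring homomorphism $\rho\co\aA_*\to H_*\Omega^2S^{2p^n+1}$ that kills the augmentation ideal $H^+$. The map of pairs $(CF,F)\to(\Omega^2S^3,\Omega J)$ gives a map of relative Thom spectra $\Sigma^{\infty}\Sigma F\to\overline y$. On homology, its composite with $\rho$ is the homology suspension, up to sign.

Let $u\in H_{2p^{n+i}-2}F$ be obtained from the bottom class by applying the top Dyer--Lashof operation $i$ times. Its suspension is nonzero \cite{Coh}. It lies in the Snaith summand $F'$ of weight $p^i$ \cite{Sna}, whose cells have dimension at least $p^i\delta$. The map $y_*F'\to H_*F'$ is onto in degrees at most $p^i\delta+\delta$, and
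\[
|u|=p^i\delta+2(p^i-1)\leq p^i\delta+\delta.
\]
So $u$ lifts to $y_*F'$. The Hurewicz image of a lift is $1\otimes u$ modulo $H^+\otimes H_*F'$. Its image under $y\otimes\Sigma F'\to y\otimes\overline y\to\overline y$ is therefore a homotopy class $z$ whose Hurewicz image is not killed by $\rho$.

Represent this Hurewicz image by $a\in\aA_*$. It is primitive in $\aA_*/H$, so $\psi(a)-1\otimes a\in\aA_*\otimes H$. Let $\pi$ be the projection from $\aA_*$ to the quotient Hopf algebra $\aA_*/H^+\aA_*$. Then
\[
(1\otimes\pi)\psi(a)=a\otimes1+1\otimes\pi(a).
\]
In particular, $\pi(a)$ is primitive. On the other hand, put
\[
a'=\sum_{k=0}^i\zeta_{i-k}^{p^{n+k}}\tau_{n+k}.
\]
The coefficients lie in $H$. The coproduct formula and the identity $\sum_j\zeta_{r-j}^{p^j}\xi_j=0$ for $r>0$ give
\[
(1\otimes\pi)\psi(a')=a'\otimes1+1\otimes\tau_{n+i}.
\]
So $\tau_{n+i}$ is also primitive in the quotient. Primitives of odd degree inject into the indecomposables, and hence $\pi(a)=c\tau_{n+i}$ for some $c\in\mb F_p$. It follows that $a-ca'$ is coinvariant for the quotient Hopf algebra, which means that it lies in $H$. Since $a\notin H$, we have $c\neq0$.

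Let $v_{n+i}$ be the boundary of $z$. The cofiber of $v_{n+i}$ maps to $H\mb F_p$ and takes the new cell to $ca'$ modulo $H$. Finally, $Q_n$ is computed from the coefficient of $\tau_n$ in the left factor of $\psi$. It vanishes on $H$ and takes $a'$ to $\pm\zeta_i^{p^n}$.
\end{proof}

The ring map $y_*y=\pi_*(y\otimes y)\to H$ is onto in degrees at most $\delta$. Since $H$ is generated in those degrees, it is onto. Lift a homogeneous basis of $H$ to $y_*y$. The lifts exhibit $y\otimes y$ as a free module over the first factor, as we can check after applying $H\mb F_p\otimes_y-$. Therefore $Y_*Y=Y_*y$ is a free left $Y_*$-module on the same basis. Let $\mathrm{Fil}_s$ be the span of the basis elements of degree at most $s$. This filtration is exhaustive, vanishes for $s<0$, and has associated graded $Y_*\otimes H$.

\begin{defn}
A self-map of $Y$ of even degree $r$ \emph{has symbol} $\sigma\co H\to H$ if its action on $Y$-homology carries each $\mathrm{Fil}_s$ into $\mathrm{Fil}_{s+r}$ and induces $1\otimes\sigma$ on the associated graded.
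\end{defn}

Symbols are compatible with sums and composites. We use Sweedler's notation $\psi(a)=\sum a_{(1)}\otimes a_{(2)}$.

\begin{prop}
\label{prop:symbols}
The following symbols are realized.
\begin{enumerate}
\item For $r$ even and any linear functional $\varphi\co H_r\to\mb F_p$, there is a map $\wt\varphi\co y\to\Sigma^ry$ whose localization has symbol $D_\varphi(a)=\sum a_{(1)}\varphi(a_{(2)})$.
\item For $1\leq i\leq n$ there is a self-map $u_i$ of $Y$ whose symbol is multiplication by $\zeta_i^{p^n}$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $y$ is connective and $\pi_0y=\mb F_p$, the symbol of an even degree self-map of $y$ is its effect on mod $p$ homology. Since $y\otimes y$ is free, the map $y^*y=\Hom_{y_*}(y_*y,y_*)\to H^*y$ is onto. Let $\wt\varphi$ be a lift of $\varphi$. It induces a comodule map $g\co H\to H$ with $\varepsilon g=\varphi$, and so $g=(1\otimes\varepsilon)\psi g=(1\otimes\varphi)\psi$. This proves (1).

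For (2), filter $y_*y$ using the Whitehead tower of the first factor. This filtration is multiplicative, with associated graded ring $y_*\otimes H$. A class of degree $r$ comes from $\tau_{\geq j}y\otimes y$ exactly when it is a combination of basis elements of degree at most $r-j$.

Let $\eta_R\co y_*\to y_*y$ be induced by the inclusion of the second factor. The spectrum $\tau_{\leq\delta}y$ is the fiber of $Q_n\co H\mb F_p\to\Sigma^{\delta+1}H\mb F_p$. Lemma~\ref{lem:classes} therefore says that, after rescaling $v_{n+i}$, the class $\eta_R(v_{n+i})$ has leading term $v_n\otimes\zeta_i^{p^n}$. The leading term of $\eta_R(v_n)$ is $v_n\otimes1$, by the proof of Lemma~\ref{lem:Ylocal}.

For $0\leq i\leq n$, let $\mu_i$ be the self-map of $Y$ given by right multiplication by $v_{n+i}$. It acts on $Y_*y$ as right multiplication by $\eta_R(v_{n+i})$. So it raises $\mathrm{Fil}$ by at most $|v_{n+i}|-\delta$, and on the associated graded it is
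\[
c\otimes a\mapsto cv_n\otimes a\zeta_i^{p^n},
\]
where $\zeta_0=1$. In particular, $\mu_0$ is bijective on each $\mathrm{Fil}_s$. The maps $u_i=\mu_0^{-1}\mu_i$ have the required symbols.
\end{proof}

\subsection{$Y(n)$ as a wedge of telescopes}

Let $\Gamma=\mb F_p[\zeta_1^{p^n},\dots,\zeta_n^{p^n}]$. This is a sub-Hopf algebra of $H$, concentrated in even degrees, and $H$ is free over it of rank $2^np^{n^2}$. For $I=(i_1,\dots,i_n)\in\mb N^n$ we write
\[
\ell^I=\prod_j\big(\zeta_j^{p^n}\big)^{i_j},\qquad u^I=u_1^{i_1}\cdots u_n^{i_n},
\]
and $|I|$ for their common degree.

\begin{prop}
\label{prop:splitting}
There is a nonzero $Q\in\cC$ and an equivalence $Y\simeq\bigoplus_{I\in\mb N^n}\Sigma^{|I|}Q$.
\end{prop}

\begin{proof}
Choose a graded $\Gamma$-linear retraction $\gamma\co H\to\Gamma$, and define $\sigma\co H\to H$ by
\[
\sigma(a)=\sum a_{(1)}\,\chi\gamma(a_{(2)}).
\]
For $\ell\in\Gamma$ the antipode identity gives $\sigma(\ell a)=\varepsilon(\ell)\sigma(a)$. The counit identity gives $\sigma(a)\equiv a$ modulo $\Gamma^+H$. So $\sigma$ is an idempotent with kernel $\Gamma^+H$. Its image is finite-dimensional, and multiplication $\Gamma\otimes\sigma H\to H$ is an isomorphism.

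Write $\chi\gamma=\sum_I\ell^I\varphi_I$ with $\varphi_I\co H_{|I|}\to\mb F_p$, so that $\sigma=\sum_I\ell^ID_{\varphi_I}$. The maps $\wt\varphi_I$ of Proposition~\ref{prop:symbols} assemble to a map
\[
y\to\prod_I\Sigma^{|I|}y\simeq\bigoplus_I\Sigma^{|I|}y,
\]
where the sum and product agree by connectivity. Localize this, and compose with the map $\bigoplus\Sigma^{|I|}Y\to Y$ given by the $u^I$. The result is a self-map $g$ of $Y$ with symbol $\sigma$.

The map $g(1-g)$ lowers filtration, so it is nilpotent on each $\mathrm{Fil}_s$. Each $\mathrm{Fil}_s$ is therefore the direct sum of a part where $1-g$ is nilpotent and a part where $g$ is nilpotent. Let $Q=g^{-1}Y$ and $Q'=(1-g)^{-1}Y$ be the mapping telescopes. The map $Y\to Q\oplus Q'$ is a $Y_*$-isomorphism between objects of $\lL$, and so it is an equivalence by Theorem~\ref{thm:Yclass}. The summand $Y_*Q$ of $Y_*Y$ has associated graded $Y_*\otimes\sigma H$.

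Restricting the $u^I$ to $Q$ gives a map $\bigoplus\Sigma^{|I|}Q\to Y$. On $Y$-homology it is filtered, once we shift the filtration on the summand indexed by $I$ by $|I|$. On the associated graded it is the isomorphism $Y_*\otimes\Gamma\otimes\sigma H\to Y_*\otimes H$. It is therefore an equivalence, again by Theorem~\ref{thm:Yclass}.

It remains to show that $Q\in\cC$. The $Y$-module $Y\otimes Q$ is free of finite rank. If $Y$ acts on $L_n^fV$, then the telescope $Z=L_n^fDV\simeq\Hom(L_n^fV,L_n^f\mb S)$ is a right $Y$-module. Hence
\[
Z\otimes Q\simeq Z\otimes_Y(Y\otimes Q)
\]
lies in $\cC$. Since $Z$ generates $\cC$, it follows that $V'\otimes Q\simeq L_n^fV'\otimes Q$ lies in $\cC$ for every finite $V'$ of type at least $n$. By Lemma~\ref{lem:Ylocal}, the unit of $y$ factors through such a $V'$. The composite
\[
Q\to V'\otimes Q\to Y\otimes Y\to Y\to Q
\]
is then the identity, so $Q\in\cC$.
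\end{proof}

\begin{thm}
\label{thm:Ywedge}
The spectrum $Y(n)$ is an infinite wedge of telescopes of height $n$.
\end{thm}

\begin{proof}
We show that a positive multiple of $[Q]\in K_0(\cC)$ lies in the subgroup generated by telescopes. Let
\[
B=v^{-1}\big(\MU/p\otimes_{\MU}\MU/v_1\otimes_{\MU}\cdots\otimes_{\MU}\MU/v_{n-1}\big).
\]
Its homotopy $B_*=v^{-1}\MU_*/I_n$ is a polynomial algebra over the graded field $K(n)_*$.

By Lemma~\ref{lem:Ylocal}, $\MU\otimes Y\simeq v^{-1}\MU\otimes y$, so its homotopy is free over $B_*$. The unit of this $\MU$-algebra extends over $\MU/v_i$ for each $i<n$. Multiplying these extensions gives a map $B\to\MU\otimes Y$. Multiplying further, we see that every homotopy class of $\MU\otimes Y$ extends to an $\MU$-module map from a suspension of $B$. The same is then true for its retracts. A module with this extension property and with $B_*$-free homotopy is a wedge of suspensions of $B$. In particular, this describes $\MU\otimes Y$. Since $B$ is perfect over $v^{-1}\MU$, Proposition~\ref{prop:splitting} makes it a retract of a finite wedge of suspensions of $\MU\otimes Q$. Thus $B\in\cC(\MU)$.

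The $B_*$-module $\MU_*Q$ is projective, and it is finitely generated because $\MU\otimes Q$ is perfect over $v^{-1}\MU$. It is defined over a polynomial subalgebra on finitely many variables, so it is stably free as a graded module, by Hilbert's syzygy theorem. After adding finitely many suspensions of $B$, the module $\MU\otimes Q$ therefore becomes a finite wedge of suspensions of $B$. So $[\MU\otimes Q]=c[B]$ in $K_0(\cC(\MU))$ for some integer $c$.

Now choose a generalized Moore spectrum $V$ of type $n$ that is a ring \cite{Bur}, with
\[
\MU_*V=\MU_*/(p^{i_0},v_1^{i_1},\dots,v_{n-1}^{i_{n-1}}).
\]
Multiplying extensions of the unit as before shows that $\MU\otimes V$ is the tensor product over $\MU$ of the modules $\MU/v_j^{i_j}$. Each of these is filtered by $i_j$ even suspensions of $\MU/v_j$. Hence $[\MU\otimes L_n^fV]=c'[B]$, where $c'=i_0\cdots i_{n-1}>0$.

By Proposition~\ref{prop:K0}, the class $c'[Q]-c[L_n^fV]$ is torsion. So there is an $r>0$ such that $r[Q]$ is a multiple of $[L_n^fV]$. Any wedge of $r$ even suspensions of $Q$ is nonzero and has class $r[Q]$, so it is a telescope by Thomason's theorem. Grouping the summands in Proposition~\ref{prop:splitting} into sets of size $r$ finishes the proof.
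\end{proof}

\begin{thebibliography}{BHLS}

\bibitem[Ang]{Ang} V. Angeltveit, \emph{Topological Hochschild homology and cohomology of $A_\infty$ ring spectra}, Geom. Topol. 12 (2008), 987--1032.

\bibitem[AB]{AB} O. Antol\'in-Camarena and T. Barthel, \emph{A simple universal property of Thom ring spectra}, J. Topol. 12 (2019), 56--78.

\bibitem[BM]{BM} M. Basterra and M. A. Mandell, \emph{The multiplication on BP}, J. Topol. 6 (2013), 285--310.

\bibitem[BL]{BL} J. Beardsley and T. Lawson, \emph{Skeleta and categories of algebras}, arXiv preprint, 2021.

\bibitem[Bur]{Bur} R. Burklund, \emph{Multiplicative structures on Moore spectra}, arXiv:2203.14787.

\bibitem[BHLS]{BHLS} R. Burklund, J. Hahn, I. Levy and T. M. Schlank, \emph{$K$-theoretic counterexamples to Ravenel's telescope conjecture}, arXiv:2310.17459.

\bibitem[Car]{Car} C. Carrick, \emph{Chromatic defect, Wood's theorem, and higher real $K$-theories}, arXiv:2402.17519.

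\bibitem[Coh]{Coh} F. R. Cohen, \emph{The homology of $\mathcal C_{n+1}$-spaces, $n\geq0$}, in The homology of iterated loop spaces, Lecture Notes in Math. 533, Springer, 1976.

\bibitem[DHS]{DHS} E. S. Devinatz, M. J. Hopkins and J. H. Smith, \emph{Nilpotence and stable homotopy theory I}, Ann. of Math. 128 (1988), 207--241.

\bibitem[HY]{HY} J. Hahn and A. Yuan, \emph{Multiplicative structure in the stable splitting of $\Omega SL_n(\mb C)$}, Adv. Math. 348 (2019); arXiv:1710.05366.

\bibitem[HS]{HS} M. J. Hopkins and J. H. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. 148 (1998), 1--49.

\bibitem[Mah]{Mah} M. Mahowald, \emph{Ring spectra which are Thom complexes}, Duke Math. J. 46 (1979), 549--559.

\bibitem[MRS]{MRS} M. Mahowald, D. Ravenel and P. Shick, \emph{The triple loop space approach to the telescope conjecture}, in Homotopy methods in algebraic topology, Contemp. Math. 271, Amer. Math. Soc., 2001, 217--284.

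\bibitem[Mil]{Mil} H. Miller, \emph{Finite localizations}, Bol. Soc. Mat. Mexicana 37 (1992), 383--389.

\bibitem[Mit]{Mit} S. A. Mitchell, \emph{A filtration of the loops on $SU(n)$ by Schubert varieties}, Math. Z. 193 (1986), 347--362.

\bibitem[Nee]{Nee} A. Neeman, \emph{The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992), 547--566.

\bibitem[Rav84]{Rav84} D. C. Ravenel, \emph{Localization with respect to certain periodic homology theories}, Amer. J. Math. 106 (1984), 351--414.

\bibitem[Rav86]{Rav86} D. C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.

\bibitem[Rav92]{Rav92} D. C. Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Studies 128, Princeton University Press, 1992.

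\bibitem[Sna]{Sna} V. P. Snaith, \emph{A stable decomposition of $\Omega^nS^nX$}, J. London Math. Soc. 7 (1974), 577--583.

\bibitem[Tho]{Tho} R. W. Thomason, \emph{The classification of triangulated subcategories}, Compositio Math. 105 (1997), 1--27.

\end{thebibliography}

\end{document}
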